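\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumerate}
\usepackage{a4wide}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\bfv}{\mathbf{v}}
\newcommand{\bfw}{\mathbf{w}}
\newcommand{\bfz}{\mathbf{z}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfU}{\mathbf{U}}
\newcommand{\bfo}{\mathbf{0}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Osc}{\mathrm{Osc}}
\newcommand{\ii}{\mathrm{i}}
\allowdisplaybreaks

\title{Log-normal local limits beyond $t$-PNG}
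\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the $t$-PNG model, Poisson points emit a vertical and a horizontal ray, and two rays that meet either both stop or both continue. With zero boundary, this model is known to converge locally to its stationary version. We prove that among the models in which rays may also be emitted or stopped one at a time, $t$-PNG is the only one that has a stationary version. We then find what replaces local convergence in all the other models whose two kinds of rays are balanced on average. The logarithm of the distance from $(n,n)$ to the next vertical line, divided by $\sqrt{\frac32\log\log n}$, converges to a standard Gaussian variable. For horizontal lines the limit is the negative of the same variable. The constant $\frac32$ does not depend on the model. The class includes ballistic annihilation with random input and Shor's greedy up-right matching. In the proof, we derive a scale-dependent equation of state for the densities of the two kinds of lines and combine it with L\'evy's characterization of Brownian motion.
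\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background.}
Let each point of a Poisson process in the quadrant emit one ray upwards and one to the right, and stop two rays when they meet. The result is Hammersley's process \cite{Hamm_72}, or equivalently the space-time picture of polynuclear growth (PNG) \cite{Prah_Spoh_02}. Aldous and Diaconis \cite{Aldo_Diac_95} showed that far from the origin its lines cut bounded intervals in Poisson processes. The stationary version that appears in this limit is the starting point of the coupling proof of cube root fluctuations by Cator and Groeneboom \cite{Cato_Groe_05,Cato_Groe_06}.

In the $t$-PNG model of Aggarwal, Borodin and Wheeler \cite{Agga_Boro_Whee_23}, two meeting rays toss one coin and both continue with probability $t$. Drillick and Lin \cite{Dril_Lin_24} found its stationary versions and conjectured that they describe the local limits of the zero-boundary model. Bal\'azs, Bestwick, Borisov, Emrah and Jay \cite{BBBEJ_25} proved this conjecture using second class particles.

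In both models rays are born in pairs and stopped in pairs. This conservation law is what makes the lines the level lines of a height function. Many close relatives do not obey it. In ballistic annihilation with coalescence \cite{Blyt_Evan_Kafr_00}, one of two colliding particles may survive. The same happens in the Hammersley trees of Basdevant, Gerin, Gou\'er\'e and Singh \cite{BGGS_18}, where one direction is favoured. Boyer, Casse, Enriquez and Singh \cite{BCES_23} and Casse \cite{Cass_24} consider general collision rules for lines that can also split and turn, and find Poisson stationary versions when the rates of these moves are suitably tuned. It is natural to ask whether local convergence to a stationary model survives when the conservation law holds only on average.

One model of this kind is classical. If each Poisson point emits a single ray in a random direction and meeting rays annihilate, the rays form a greedy \emph{up-right matching}, which arises in the analysis of bin packing \cite{Karp_Luby_Marc_84,Shor_86}. A theorem of Shor \cite{Shor_86}, Leighton and Shor \cite{Leig_Shor_89}, and Rhee and Talagrand \cite{Rhee_Tala_88} states that about $n^{1/2}(\log n)^{3/4}$ out of $n$ points stay unmatched. The same logarithm governs the correlation length of the planar random field Ising model (Ding and Wirth \cite{Ding_Wirt_23}). Leading constants in related variational problems were recently obtained by Otto and coauthors \cite{Otto_Palm_Wagn_25,Chen_Otto_Palm_26}. We are not aware of a local limit law for the matching model, or for any of the critical models defined below.

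The closest precedent for our results comes from a different problem. Morfe, Otto and Wagner \cite{Morf_Otto_Wagn_25} relate the intermittency of diffusion in a critical divergence-free drift to a geometric Brownian motion, whose time is the logarithm of the effective diffusivity. We find a similar structure, but the argument is different because there is no linear equation to homogenize.

\subsection{Results and methods}\label{sc:resmeth}

A \emph{ray model} is defined as follows. The \emph{nucleations} form a unit intensity Poisson process on $\bbR^2_{>0}$. Independently, each of them emits an upward ray, a rightward ray, or both. We write $\beta_V$ for the probability that a vertical ray is emitted and $\beta_H$ for the probability that a horizontal ray is emitted. When a vertical and a horizontal ray meet, one of the four outcomes in Figure \ref{fig:outcomes} is chosen independently, with probabilities $t,p,q,r$. The vertical ray is thus stopped with probability $\kappa_V=q+r$, and the horizontal one with probability $\kappa_H=p+r$. We always assume that $\beta_V,\beta_H,\kappa_V,\kappa_H>0$. The traces of the rays are called \emph{lines}.

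\begin{figure}[ht]
\begin{center}
\begin{tikzpicture}[scale=0.8]
 \begin{scope}
  \draw[gray](0,0) rectangle (2,2);
  \draw[very thick,->](1,0)--(1,2);\draw[very thick,->](0,1)--(2,1);
  \node at (1,-.4){$t$};
 \end{scope}
 \begin{scope}[xshift=3cm]
  \draw[gray](0,0) rectangle (2,2);
  \draw[very thick,->](1,0)--(1,2);\draw[very thick](0,1)--(1,1);
  \node at (1,-.4){$p$};
 \end{scope}
 \begin{scope}[xshift=6cm]
  \draw[gray](0,0) rectangle (2,2);
  \draw[very thick](1,0)--(1,1);\draw[very thick,->](0,1)--(2,1);
  \node at (1,-.4){$q$};
 \end{scope}
 \begin{scope}[xshift=9cm]
  \draw[gray](0,0) rectangle (2,2);
  \draw[very thick](1,0)--(1,1)--(0,1);
  \node at (1,-.4){$r$};
 \end{scope}
\end{tikzpicture}
\caption{The outcomes of a meeting and their probabilities.}\label{fig:outcomes}
\end{center}
\end{figure}

\emph{Boundary data} consist of \emph{sources} on the positive horizontal axis, which emit vertical rays, and \emph{sinks} on the positive vertical axis, which emit horizontal rays. They may have any joint law, provided that bounded sets contain finitely many of them and that they are independent of the nucleations and the outcomes. The boundary data are \emph{stationary} if, for every $\bfv\in\bbR^2_{\ge0}$, the lines that enter the quadrant $\bfv+\bbR^2_{>0}$, shifted by $-\bfv$, form boundary data with the same law.

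The $t$-PNG model is the case $\beta_V=\beta_H=1$, $p=q=0$. We call a ray model \emph{balanced} if
\[
 \frac{\beta_V}{\kappa_V}=\frac{\beta_H}{\kappa_H},
\]
and \emph{critical} if it is balanced but is not $t$-PNG. For instance, if the two rays in $t$-PNG toss a coin each instead of sharing one, and $0<t<1$, then the model is critical. So is the perturbation of $t$-PNG with arbitrarily small $p=q>0$, and so is the matching model $\beta_V=\beta_H=\frac12$, $r=1$.

If lines with densities $a$ and $b$ met at rate $ab$, then a balanced model would be in equilibrium whenever $ab=\beta_V/\kappa_V$. For $t$-PNG this gives the correct stationary densities. For critical models the picture turns out to be quite different. Let $X(\bfv)$ be the distance from $\bfv$ to the first vertical line on its right, and let $Y(\bfv)$ be the distance to the first horizontal line above it. For zero-boundary $t$-PNG, \cite[Theorem 1.1]{BBBEJ_25} implies that $X(n,n)$ and $Y(n,n)$ converge to independent exponential variables.

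\begin{thm}\label{th:LogNormal}
Consider a critical ray model with zero boundary. If $\bfv=(x,y)$ and $xy\to\infty$, then
\[
 \frac{1}{\sqrt{\frac32\log\log(xy)}}\left(\log\Big(X(\bfv)\sqrt{\tfrac yx}\Big),\ \log\Big(Y(\bfv)\sqrt{\tfrac xy}\Big)\right)\xrightarrow{d}(Z,-Z),
\]
where $Z$ is a standard Gaussian variable.
\end{thm}

The rules of a ray model are invariant under the \emph{boosts} $(x,y)\mapsto(e^{\varphi}x,e^{-\varphi}y)$. In $t$-PNG the direction of $\bfv$ selects one value of $\varphi$. In a critical model the local value of $\varphi$ is Gaussian with diverging variance, in the manner of the Mermin--Wagner phenomenon \cite{Merm_Wagn_66}. In the setting of \cite{BBBEJ_25}, the two kinds of lines therefore separate completely.

\begin{cor}\label{cor:Segregation}
Consider a critical ray model with zero boundary. Fix finitely many bounded intervals of positive length on the two positive half-axes, and shift them by $\bfv$, which tends to infinity in a direction with slope in $(0,\infty)$. The numbers of lines that cross these intervals converge jointly in distribution, as $[0,\infty]$-valued variables. With probability $\frac12$ the limit is $\infty$ for all horizontal intervals and $0$ for all vertical ones, and with probability $\frac12$ it is the other way round.
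\end{cor}

The second main result characterizes $t$-PNG. It makes no moment, ergodicity or independence assumption on the sources and sinks.

\begin{thm}\label{th:Stationary}
A ray model admits stationary boundary data if and only if it is $t$-PNG for some $t\in[0,1)$.
\end{thm}

Both theorems come from a description of the lines on intermediate scales. For $\theta\in(0,1)$ and $\bfv\in(0,N]^2$, take the largest dyadic subsquare of $(0,N]^2$ that contains $\bfv$ and has side at most $\exp\{(\log N)^{1-\theta}\}$. Let $a_N(\theta,\bfv)$ be the length of the vertical lines in this square divided by its area.

\begin{thm}\label{th:Cascade}
Consider a critical ray model, and write $\Lambda=\log\log N$.
\begin{enumerate}[\normalfont (a)]
\item Suppose that the number of sources and sinks in $[0,N]^2$, divided by $N$, is tight. Let $\bfU$ be an independent uniform point of $(0,N]^2$, and set
\[
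 Z_N(\theta)=\frac{\log a_N(\theta,\bfU)-\frac34(1-\theta)\Lambda}{\sqrt{3\Lambda/2}}\quad\text{for }0<\theta<1,\qquad Z_N(1)=\frac{-\log X(\bfU)}{\sqrt{3\Lambda/2}}.
\]
As $N\to\infty$, the finite-dimensional distributions of $(Z_N(\theta))_{0<\theta\le1}$ converge to those of standard Brownian motion.
\item Suppose that the boundary is zero. Let $\widetilde\bfU$ be chosen according to length from the vertical lines in $(0,N]^2$. Then, for every $\theta\in(0,1)$,
\[
 \Lambda^{-1}\log a_N(\theta,\widetilde\bfU)\xrightarrow{p}\tfrac34(1+\theta).
\]
\end{enumerate}
\end{thm}

The overall density of lines has order $(\log N)^{3/4}$ (Corollary \ref{cor:count}). By Theorem \ref{th:Cascade}, a typical point of the plane sees the smaller density $(\log N)^{\frac34(1-\theta)+o(1)}$, while a typical point of a line sees $(\log N)^{\frac34(1+\theta)+o(1)}$. The Leighton--Shor factor is the mean of the log-normal law, $(\log N)^{3/4}=\bbE\exp\{\sqrt{3\Lambda/2}\,Z\}$, and it is produced by a vanishing fraction of the area.

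The matching model is the Poissonized form of Shor's \emph{matching Best Fit} algorithm \cite{Shor_86}. A vertical ray at abscissa $x$ is an open bin with free space $x$, a horizontal ray is a small item, and $X$ is the space wasted when the item is packed. After about $n$ items the average waste per bin has order $n^{-1/2}(\log n)^{3/4}$. Theorem \ref{th:LogNormal} shows that the waste for a typical small item is $n^{-1/2}\exp\{Z_n\sqrt{\frac32\log\log n}\}$, with $Z_n$ asymptotically standard Gaussian.

The proofs have three steps.
\begin{itemize}
\item We attach the outcomes of all meetings to the horizontal rays. The violations of the conservation law then become independent centred charges at the nucleations. Up to a smaller error, the flux of lines solves the variational problem dual to up-right matching. On scale $\rho$ its value per unit length is a slowly varying quantity $F(\rho)$ of order $(\log\rho)^{3/4}$.
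\item Let $a$ and $b$ be the densities of vertical and of suitably weighted horizontal lines in the dyadic square of side $\rho$ around $\bfU$. Using non-crossing backward paths, we prove the \emph{equation of state} $ab\approx F(\rho)^2/4$. We also show that $a$ and $b$ change very little when $\rho$ is halved.
\item As $\rho$ decreases, $a$ and $b$ are exact martingales. Write them as constant multiples of $e^{\varphi-s/2}$ and $e^{-\varphi-s/2}$. The equation of state makes $s$ almost deterministic, and then $\varphi$ has to be close to a Brownian motion in the time $s$. The total time is $2\log F(N)\approx\frac32\log\log N$.
\end{itemize}
The only substantial outside input for critical models is the order of magnitude in the up-right matching theorem. We do not determine whether the whole local picture converges once the random boost is undone.

\subsection{Organization of the paper}
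Section \ref{S:Charges} introduces the charges and the backward paths. Section \ref{S:Shape} collects estimates on the variational problem. The equation of state is proved in Section \ref{S:State}. Section \ref{S:CLT} turns it into a central limit theorem and relates the densities to the distances $X$ and $Y$. Section \ref{S:PfLocal} proves Theorems \ref{th:LogNormal} and \ref{th:Cascade} and Corollary \ref{cor:Segregation}, and Section \ref{S:PfStat} proves Theorem \ref{th:Stationary}.

\section{Charges and backward paths}\label{S:Charges}

A general ray model has no height function. In this section we construct a substitute and compare it with a last passage problem. The boundary data are arbitrary.

Give every horizontal ray, including those of the sinks, its own i.i.d.\ sequence of outcomes. Cut the sequence after the first outcome that stops the horizontal ray, and call the result the \emph{word} of the ray. Draw the horizontal rays in order of increasing height, and use the letters of each word at the successive meetings of its ray. Every meeting uses a fresh letter, so this constructs the ray model. Given the picture to the left of a fixed abscissa, the unused parts of the words of the rays that pass it are again independent words.

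For a nucleation or sink $\bfz$, let $k(\bfz)$ be the length of its word and let $k'(\bfz)$ be the number of its letters that stop a vertical ray. Both are $0$ if $\bfz$ emits no horizontal ray. The \emph{weight} of $\bfz$ is $\omega(\bfz)=1+k(\bfz)$, and the \emph{charge} of a nucleation is
\[
 \chi(\bfz)=\one\{\bfz\text{ emits a vertical ray}\}-k'(\bfz).
\]
These marks of the nucleations are i.i.d., $|\chi|\le\omega$, and $\omega$ has an exponential moment.

\begin{lem}\label{lm:charge}
A ray model is critical if and only if $\bbE\chi=0$ and $\bbP\{\chi\ne0\}>0$.
\end{lem}
\begin{proof}
By Wald's identity $\bbE\chi=\beta_V-\beta_H\kappa_V/\kappa_H$, which vanishes exactly for balanced models. In $t$-PNG we have $\chi=0$. Conversely, suppose that $\chi=0$ a.s. A nucleation with only a vertical ray has charge $1$, so $\beta_H=1$. Since $\beta_V>0$, a word a.s.\ has $k'=1$, and hence $\beta_V=1$. The one-letter word $p$ has $k'=0$, so $p=0$ and $r>0$. The word $qr$ has $k'=2$, so $q=0$.
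\end{proof}

Let $V(x,x';y)$ be the number of vertical rays with abscissa in $(x,x']$ that are present just above height $y$. If a horizontal ray starts at an abscissa at most $x$, its \emph{load} at $x$ is the number of letters in its word that stop a vertical ray and have not been used at abscissas up to and including $x$. Otherwise its load at $x$ is $0$. A ray with positive load at $x$ has not yet been stopped. Let $H(x;y,y')$ be the total load at $x$ of the rays with height in $(y,y']$.

For $\bfu=(x,y)\le\bfv=(x',y')$ in the coordinatewise order, set
\[
 R(\bfu,\bfv)=(x,x']\times(y,y'],\qquad\tau(\bfu,\bfv)=\sqrt{(x'-x)(y'-y)}.
\]
We write functions of $(\bfu,\bfv)$ also as functions of the rectangle $R=R(\bfu,\bfv)$, and we denote the coordinates of a point $\bfw$ by $x_\bfw,y_\bfw$. Let $Q(D)$ be the total charge of the nucleations in a set $D$. The number of vertical rays stopped in $R$ is $H(x;y,y')+\sum_{\bfz\in R}k'(\bfz)-H(x';y,y')$. Therefore
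\begin{equation}\label{eq:Phi}
 \Phi(\bfu,\bfv):=H(x;y,y')+V(x,x';y')=V(x,x';y)+H(x';y,y')+Q(R).
\end{equation}
The function $\Phi$ is non-negative, and for $t$-PNG it is the increment of the height function. For $\bfu\le\bfw\le\bfv$, applying \eqref{eq:Phi} to the rectangle $R'=(x_\bfu,x_\bfw]\times(y_\bfw,y_\bfv]$ gives
\begin{equation}\label{eq:cocycle}
 \Phi(\bfu,\bfv)=\Phi(\bfu,\bfw)+\Phi(\bfw,\bfv)+Q(R').
\end{equation}

Call $D\subseteq\bbR^2$ an \emph{upper-left set} if it is closed under moving up and moving left. With the maxima taken over such sets, define
\[
 S(R)=\max_DQ(D\cap R),\qquad S^-(R)=\max_D\,\{-Q(D\cap R)\},\qquad\Osc(R)=S(R)+S^-(R).
\]
A rectangle $(x,x']\times(y,y']$ is the difference of two nested upper-left sets, and so is its intersection with $D$. Hence
\begin{equation}\label{eq:osc}
 |Q(D\cap\widetilde R)|\le\Osc(R)\quad\text{for every rectangle }\widetilde R\subseteq R\text{ and every upper-left set }D.
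\end{equation}
A \emph{staircase} is an up-right path made of finitely many horizontal and vertical steps. The sets of nucleations in $R$ cut out by upper-left sets are exactly those cut out by the regions to the left of staircases from $\bfu$ to $\bfv$. Thus
\begin{equation}\label{eq:super}
 S(\bfu,\bfv)\ge S(\bfu,\bfw)+S(\bfw,\bfv)+Q(R'),
\end{equation}
with equality when $\bfw$ lies on an optimal staircase. Finally, let $W(R)$ be the largest total weight of a chain of nucleations in $R$, that is, of a set that is totally ordered by $\le$.

We now fix a rectangle $R_0=R(\bfo,\bfv_0)$ and work in its closure. Let $\omega_*$ be the largest weight among the nucleations in $R_0$ and the sinks whose rays have a meeting in $R_0$. Choose $\eta>0$ smaller than all distances between $0$ and the abscissas of the nucleations and sources in $\overline{R_0}$, and between these abscissas themselves. Suppose that the horizontal ray of $\bfz$ has positive load exactly on a non-empty interval $[x_\bfz,x')$. Its \emph{barrier} is then the open segment $(x_\bfz-\eta,x')\times\{y_\bfz\}$.

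The \emph{backward path} from $\bfv$ moves left while it is on a barrier, moves down otherwise, and ends when it reaches an axis. Its motion depends only on its current position. Two backward paths that meet therefore coalesce, and they never cross. For Hammersley's process this is the usual way of reading off a longest chain from the lines.

\begin{lem}\label{lm:variational}
For all $\bfu\le\bfv$ in $\overline{R_0}$ we have $\Phi(\bfu,\bfv)\ge S(\bfu,\bfv)$. If $\bfu$ lies on the backward path from $\bfv$, then also
\[
 \Phi(\bfu,\bfv)\le S(\bfu,\bfv)+W(\bfu,\bfv)+\omega_*.
\]
\end{lem}
\begin{proof}
Take a staircase with corners $\bfu=\bfw_0\le\dots\le\bfw_m=\bfv$, and let $D$ be the region to its left. Iterating \eqref{eq:cocycle} gives
\[
 \Phi(\bfu,\bfv)=Q(D\cap R(\bfu,\bfv))+\sum_{i<m}\Phi(\bfw_i,\bfw_{i+1}).
\]
The sum is non-negative, which proves the first claim.

For the second claim, use the backward path as the staircase. A vertical step passes through no barrier, so it contributes $0$. A horizontal step runs along the barrier of some $\bfz$. The vertical rays counted by this step are the ray of $\bfz$ and survivors of meetings with the horizontal ray of $\bfz$. There are at most $\omega(\bfz)$ of them. If the step lies above height $y_\bfu$ and contributes anything, then it passes through $\bfz$, which is a nucleation in $R(\bfu,\bfv)$. These nucleations form a chain. The step at height $y_\bfu$, if there is one, contributes at most $\omega_*$.
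\end{proof}

\begin{cor}\label{cor:apriori}
Let $B_0$ be the number of sources plus the total initial load of the sinks in $\overline{R_0}$, and let $\Gamma=2\,\Osc(R_0)+W(R_0)+\omega_*$. For all $\bfv=(x,y)\in R_0$,
\begin{align}
 \max\{V(0,x;y),H(x;0,y)\}&\le B_0+\Gamma,\label{eq:max}\\
 \min\{V(0,x;y),H(x;0,y)\}&\le\Gamma.\label{eq:min}
\end{align}
If the boundary is zero, then
\begin{equation}\label{eq:zero}
 S(\bfo,\bfv)\le V(0,x;y)\le S(\bfo,\bfv)+W(\bfo,\bfv)+\omega_*.
\end{equation}
\end{cor}
\begin{proof}
Let $\bfe$ be the end of the backward path from $\bfv$. Then $\Phi(\bfo,\bfe)\le B_0$. By \eqref{eq:cocycle}, \eqref{eq:super} and Lemma \ref{lm:variational},
\[
 S(\bfo,\bfv)\le\Phi(\bfo,\bfv)\le B_0+S(\bfo,\bfv)+W(\bfo,\bfv)+\omega_*.
\]
Together with \eqref{eq:Phi} and \eqref{eq:osc} this gives \eqref{eq:max} and \eqref{eq:zero}. If $\bfe$ is on the vertical axis, then $V(0,x;y)\le\Phi(\bfe,\bfv)$. Otherwise $H(x;0,y)\le\Phi(\bfe,\bfv)-Q(R(\bfe,\bfv))$. In either case \eqref{eq:min} follows.
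\end{proof}

\section{Shape function}\label{S:Shape}

This section shows that $S(R)$ is close to $\tau(R)$ times a slowly varying factor. Until Section \ref{S:PfStat} the model is critical. The positive constants $c,C$ and those implicit in $O(\cdot)$ depend only on the model, unless stated otherwise.

By translation and boost invariance, the joint law of $S(R),S^-(R),Q(R),W(R)$ depends only on $\tau=\tau(R)$. Define the \emph{shape function} $g$ and its normalized form $F$ by
\[
 g(\tau)=\bbE S(R),\qquad F(\tau)=\sup_{0<\sigma\le\tau}\frac{g(\sigma)}\sigma.
\]
We have $S^-(R)=\max_DQ(R\setminus D)-Q(R)$. Rotating $R$ by a half turn therefore shows that $\bbE S^-(R)=g(\tau)$ as well. Applying \eqref{eq:super} to squares shows that $g$ is superadditive. Since $g\ge0$, it is also non-decreasing, and $g(\tau)\ge\lfloor\tau/\sigma\rfloor g(\sigma)$. Thus
\begin{equation}\label{eq:gF}
 (1-\gamma)\,\tau F(\gamma\tau)\le g(\tau)\le\tau F(\tau)\qquad\text{for }0<\gamma<1.
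\end{equation}

We use the up-right matching theorem in the following form. Its equivalence with the usual statement about unmatched points is Hall's marriage theorem.

\begin{thm}[\cite{Shor_86,Leig_Shor_89,Rhee_Tala_88}]\label{th:LS}
Let $\bfz_1,\dots,\bfz_n$ be independent uniform points of the unit square, and let $\epsilon_1,\dots,\epsilon_n$ be independent fair signs. For $n\ge2$, the expectation of $\max_D\sum_i\epsilon_i\one\{\bfz_i\in D\}$, with the maximum over upper-left sets, lies between two positive constant multiples of $n^{1/2}(\log n)^{3/4}$.
\end{thm}

\begin{lem}\label{lm:order}
For all large $\tau$, we have $c(\log\tau)^{3/4}\le g(\tau)/\tau\le F(\tau)\le C(\log\tau)^{3/4}$.
\end{lem}
\begin{proof}
Write $g_\zeta$ for the shape function when the charges are distributed as $\zeta$, and $g_\pm$ when they are fair signs. Theorem \ref{th:LS} gives $g_\pm(\tau)\le C\tau(\log(2+\tau))^{3/4}$ for all $\tau>0$, and a matching lower bound for large $\tau$.

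Let $\zeta=\chi-\chi'$, where $\chi'$ is an independent copy of $\chi$. Jensen's inequality and $\bbE S^-=\bbE S$ give $g\le g_\zeta\le2g$. The variable $\zeta$ is symmetric and integer-valued. The numbers $\pi_i=\bbP\{|\zeta|\ge i\}$ decay exponentially, and $\pi_1>0$ by Lemma \ref{lm:charge}. Conditioning on the signs of the charges gives $g_\zeta(\tau)\ge g_\pm(\tau\sqrt{\pi_1})$. The decomposition $\zeta=\sum_{i\ge1}\operatorname{sgn}(\zeta)\one\{|\zeta|\ge i\}$ gives $g_\zeta(\tau)\le\sum_{i\ge1}g_\pm(\tau\sqrt{\pi_i})$.
\end{proof}

\begin{lem}\label{lm:conc}
If $\tau=\tau(R)\ge1$ and $\lambda>0$, then each of $|S(R)-g(\tau)|$, $|S^-(R)-g(\tau)|$, $|Q(R)|$ and $W(R)$ exceeds $\lambda\tau$ with probability at most $Ce^{-c\lambda}$.
\end{lem}
\begin{proof}
Cut $R$ into $\lceil\tau^2\rceil$ pieces of area at most $1$, and let $T_i$ be the sum of $|\chi|$ over the $i$-th piece. Deleting the nucleations of this piece changes $S(R)$ by at most $T_i$. If the pieces are revealed one by one, the $i$-th increment of the Doob martingale of $S(R)$ is therefore at most $T_i+\bbE T_i$ in absolute value. The $T_i$ are independent and have a uniformly bounded exponential moment. Hence $\log\bbE e^{\gamma(S(R)-g(\tau))}\le C\gamma^2\tau^2$ for $|\gamma|\le c$. Taking $\gamma=\pm c/\tau$ proves the claim for $S$, and the same argument applies to $S^-$ and $Q$.

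For a small fixed $\gamma>0$, summing over all chains gives
\[
 \bbE e^{\gamma W(R)}\le\sum_{m\ge0}\frac{(\tau^2\,\bbE e^{\gamma\omega})^m}{(m!)^2}\le e^{C\tau}.
\]
By Jensen's inequality $\bbE e^{\gamma W(R)/\tau}\le e^C$.
\end{proof}

With $R_0=R(\bfo,\bfv)$ and zero boundary we have $\omega_*\le W(R_0)$. So \eqref{eq:zero} and the last two lemmas already determine the order of the number of lines.

\begin{cor}\label{cor:count}
In a critical ray model with zero boundary, the number of vertical lines that leave a rectangle $R(\bfo,\bfv)$ of large area $n$ has mean of order $n^{1/2}(\log n)^{3/4}$ and variance $O(n)$.
\end{cor}

We next make the concentration uniform over all rectangles in a square.

\begin{lem}\label{lm:uniform}
Let $\Sigma$ be a square of side $L$, let $M\le L$ be a positive integer, and let $\lambda\ge1$. With probability at least $1-CM^4e^{-c\lambda}$, every rectangle $R\subseteq\Sigma$ satisfies
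\[
 |S(R)-g(\tau(R))|+|Q(R)|+W(R)\le3\lambda\tau(R)+C(\lambda+F(L))LM^{-1/2}.
\]
\end{lem}
\begin{proof}
Divide $\Sigma$ into an $M\times M$ grid. With the stated probability, all four variables of Lemma \ref{lm:conc} are at most $\lambda\tau$ for every grid rectangle. Each row and each column of the grid has $\tau=LM^{-1/2}$. On this event its $\Osc$ is therefore at most $2(\lambda+F(L))LM^{-1/2}$.

Let $R$ be non-empty and let $\widehat R$ be the smallest grid rectangle containing it. The set $\widehat R\setminus R$ is a disjoint union of at most four rectangles, each contained in a row or a column. By \eqref{eq:osc}, both $|S(\widehat R)-S(R)|$ and $|Q(\widehat R)-Q(R)|$ are at most $8(\lambda+F(L))LM^{-1/2}$. Taking expectations in the same comparison gives $|g(\tau(\widehat R))-g(\tau(R))|\le8F(L)LM^{-1/2}$. It remains to note that $W(R)\le W(\widehat R)$ and $\tau(\widehat R)\le\tau(R)+2LM^{-1/2}$.
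\end{proof}

\begin{lem}\label{lm:slow}
For all large $L$, we have $0\le F(L)-F(L/2)\le C\log\log L$.
\end{lem}
\begin{proof}
Let $\sigma$ be large and $\bfv=(\sigma,\sigma)$. An optimal staircase from $\bfo$ to $\bfv$ passes through a point $\bfw$ with $x_\bfw+y_\bfw=\sigma$. There \eqref{eq:super} is an equality, and both $\tau(\bfo,\bfw)$ and $\tau(\bfw,\bfv)$ are at most $\sigma/2$. Apply Lemma \ref{lm:uniform} to this square with $M=\lceil(\log\sigma)^2\rceil$ and with $\lambda$ a large multiple of $\log\log\sigma$. Its event has positive probability, so
\[
 g(\sigma)\le2g(\sigma/2)+C\sigma\log\log\sigma.
\]
Divide by $\sigma$ and take the supremum over $\sigma\in[L/2,L]$.
\end{proof}

\section{An equation of state for the local densities}\label{S:State}

In this section we prove that the product of the two line densities around a typical point is determined by the scale of observation. We take $R_0=(0,N]^2$ with $N$ large, and assume that
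\begin{equation}\label{eq:B}
 \bbP\{\text{there are at most $N(\log N)^2$ sources and sinks in }[0,N]^2\}\to1\quad\text{as }N\to\infty.
\end{equation}
We use the parameters
\[
 \Lambda=\log\log N,\qquad A=2^{\lceil5\Lambda\rceil},\qquad\varepsilon=\Lambda^{-6},\qquad\delta=\varepsilon^4\Lambda^{-2},\qquad\rho_*=\exp\exp(\Lambda^{1/3}).
\]
For large $N$ we have $(\log N)^3\le A\le(\log N)^4$. Moreover, $\rho_*$ exceeds any fixed power of $A$, and $F(\rho_*)$ exceeds any fixed power of $\Lambda$. By \eqref{eq:B}, \eqref{eq:max} and Lemmas \ref{lm:order} and \ref{lm:conc}, the event
\[
 \cE=\big\{\omega_*\le(\log N)^2,\text{ and }V(0,N;y)\le AN,\ H(x;0,N)\le AN\text{ for all }x,y\in(0,N]\big\}
\]
has probability tending to $1$.

The dyadic subsquares of $R_0$ of generation $j$ have side $\rho_j=2^{-j}N$. For a square $B=(x_0,x_0+\rho]\times(y_0,y_0+\rho]$, define the densities
\[
 a(B)=\frac1{\rho^2}\int_{y_0}^{y_0+\rho}V(x_0,x_0+\rho;y)\,dy,\qquad
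 b(B)=\frac1{\rho^2}\int_{x_0}^{x_0+\rho}H(x;y_0,y_0+\rho)\,dx.
\]
Let $\bfU$ be an independent uniform point of $R_0$, let $B_j$ be the square of generation $j$ that contains it, and set $a_j=a(B_j)$ and $b_j=b(B_j)$. Define $j_0$ by $\rho_{j_0}=NA^{-10}$, and let $j_1$ be the largest $j$ with $\rho_j\ge\rho_*$. For $j_0\le j\le j_1$, put
\[
 K_j=\tfrac14F(\rho_j)^2,\qquad s_j=\log(K_{j_0}/K_j).
\]
Lemmas \ref{lm:order} and \ref{lm:slow} give
\begin{equation}\label{eq:clock}
 \log K_j=\tfrac32\log\log\rho_j+O(1),\qquad0\le s_{j+1}-s_j\le\varepsilon,\qquad s_{j_1}=\tfrac32(\Lambda-\Lambda^{1/3})+O(1).
\end{equation}

Let $C_0$ be a large constant. Call a square $B$ of generation $j$ \emph{regular} if the ratio $a(B)b(B)/K_j$ is within $C_0\varepsilon$ of $1$, and so are $a(B')/a(B)$ and $b(B')/b(B)$ for each of its four dyadic children $B'$.

\begin{prop}[Equation of state]\label{pr:state}
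If $C_0$ is large enough, then for all large $N$,
\[
 \bbP\big(\cE\cap\{B_j\text{ is not regular for some }j\in[j_0,j_1]\}\big)\le C(\log N)^{-2}.
\]
\end{prop}

The proof uses the nucleations only through the next lemma. Call a square $\Sigma\subseteq R_0$ of side $L$ \emph{good} if every rectangle $R\subseteq\Sigma$ satisfies
\begin{equation}\label{eq:good}
 |S(R)-F(L)\tau(R)|+|Q(R)|+W(R)+(\log N)^2\le\delta F(L)\tau(R)+LA^{-14}.
\end{equation}

\begin{lem}\label{lm:good}
For large $N$, a given square of side $L\in[\rho_*,N]$ is good with probability at least $1-1/A$. Also, $F(LA^{-21})\ge(1-\delta/4)F(L)$.
\end{lem}
\begin{proof}
Applying Lemma \ref{lm:slow} $O(\Lambda)$ times gives $F(L)-F(LA^{-21})\le C\Lambda^2\le\delta F(L)/4$. By \eqref{eq:gF} with $\gamma=1/A$, it follows that $|g(\tau)-F(L)\tau|\le\delta F(L)\tau/2$ for $LA^{-20}\le\tau\le L$. For smaller $\tau$ this difference is at most $F(L)LA^{-20}\le LA^{-19}$. Now apply Lemma \ref{lm:uniform} with $M=A^{40}$ and $\lambda=\Lambda^2$. We have $CM^4e^{-c\lambda}\le1/A$ and $3\lambda\le\delta F(L)/2$, and each remaining error term is at most $LA^{-18}$.
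\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:state}]
There are at most $2\log N$ generations. It therefore suffices to fix $j$ and show that the probability that $\cE$ occurs and $B=B_j$ is not regular is $O(1/A)$. Write $\rho=\rho_j$, $L=A^{10}\rho$ and $F=F(L)$. Let $\Sigma$ be the dyadic square of side $L$ that contains $\bfU$.

By Lemma \ref{lm:good} we may assume that $\Sigma$ is good. On $\cE$, Lemma \ref{lm:variational} then gives, for $\bfu\le\bfv$ in $\overline\Sigma$,
\begin{align}
 \Phi(\bfu,\bfv)&\ge(1-\delta)F\tau(\bfu,\bfv)-LA^{-14},\label{eq:G1}\\
 \Phi(\bfu,\bfv)&\le(1+\delta)F\tau(\bfu,\bfv)+LA^{-14}\quad\text{if $\bfu$ is on the backward path from $\bfv$.}\label{eq:G2}
\end{align}
Let $\bfe(\bfv)$ be the first point at which the backward path from $\bfv$ reaches the left or the bottom side of $\Sigma$. Write $\bfU=(x,y)$ and $\bfU-\bfe(\bfU)=(\Delta_1,\Delta_2)$, and set $\mu=\sqrt{\Delta_2/\Delta_1}$.

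\smallskip
\emph{Step 1: the path from $\bfU$ is neither too steep nor too flat.}
Let $d_0=16LA^{-5}$. Given a configuration in $\cE$, the mean of $V(x,x+d_0;y)\one\{x+d_0\le N\}$ over $\bfU$ is at most $Ad_0$, and similarly for $H$. Outside an event of probability $O(1/A)$, the point $\bfU$ is thus at distance at least $L/A$ from the sides of $\Sigma$, and
\begin{equation}\label{eq:tame}
 V(x,x+d_0;y)\le A^2d_0,\qquad H(x;y,y+d_0)\le A^2d_0.
\end{equation}
We claim that then $\Delta_1,\Delta_2\ge LA^{-5}$. If $\Delta_1<LA^{-5}=d_0/16$, then $\bfe=\bfe(\bfU)$ is on the bottom side, so $\Delta_2\ge L/A$. By \eqref{eq:G1} and \eqref{eq:G2},
\begin{align*}
 V(x,x+d_0;y)&=\Phi(\bfe,\bfU+(d_0,0))-\Phi(\bfe,\bfU)\\
 &\ge\Big(1-\delta-\frac{1+\delta}4\Big)F\sqrt{d_0\Delta_2}-2LA^{-14}\ge\frac F8A^2d_0,
\end{align*}
which contradicts \eqref{eq:tame}. The argument for $\Delta_2$ is the same, with one extra charge term from \eqref{eq:cocycle} that is bounded by \eqref{eq:good}. In particular $A^{-5/2}\le\mu\le A^{5/2}$.

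\smallskip
\emph{Step 2: all paths from $B$ leave $\Sigma$ at nearly the same place.}
Let $f(\bfv)=x_{\bfe(\bfv)}-y_{\bfe(\bfv)}$, which parametrizes the left and bottom sides of $\Sigma$ by arc length. Since backward paths do not cross, $f$ does not decrease when $\bfv$ moves right or down. Its values lie in an interval of length $2L$.

Put $\bfv^\pm=\bfv\pm(\rho,-\rho)$, and consider those $\bfv$ for which both points are in $\Sigma$. Along a line of slope $-1$, the integral of $f(\bfv^+)-f(\bfv^-)$ with respect to $x_\bfv$ is at most $4\rho L$. The integral over $\Sigma$ is therefore at most $8\rho L^2$. By Markov's inequality, $f(\bfU^+)-f(\bfU^-)\le A\rho$ outside a further event of probability at most $8/A$. Every $\bfv\in\overline B$ has $f(\bfU^-)\le f(\bfv)\le f(\bfU^+)$. Hence the coordinates of $\bfv-\bfe(\bfv)$ are
\begin{equation}\label{eq:exit}
 \Delta_1(1+O(A^{-4}))\quad\text{and}\quad\Delta_2(1+O(A^{-4}))\qquad\text{for all }\bfv\in\overline B.
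\end{equation}
The rest of the proof is deterministic.

\smallskip
\emph{Step 3: the paths are straight.}
Write $\mu(\bfu,\bfv)=\sqrt{(y_\bfv-y_\bfu)/(x_\bfv-x_\bfu)}$. Let $\bfv\in\overline B$. We claim that for $\bfu$ on the backward path between $\bfv$ and $\bfe(\bfv)$,
\begin{equation}\label{eq:straight}
 \mu(\bfu,\bfv)=\mu\,(1+O(\varepsilon^2))\qquad\text{whenever }\tau(\bfu,\bfv)\ge LA^{-13}.
\end{equation}
Take $\bfu\le\bfw$ on this path with $\tau(\bfw,\bfv)\ge\max\{\tau(\bfu,\bfv)/2,\,LA^{-13}\}$. In \eqref{eq:cocycle}, apply \eqref{eq:G1} on the left, and \eqref{eq:G2} and \eqref{eq:good} on the right. This yields
\[
 \tau(\bfu,\bfw)+\tau(\bfw,\bfv)\ge(1-8\delta)\tau(\bfu,\bfv).
\]
Let $\alpha_1,\alpha_2\in[\frac14,1]$ be the ratios of the coordinates of $\bfv-\bfw$ to those of $\bfv-\bfu$. Then
\[
 1-8\delta\le\sqrt{\alpha_1\alpha_2}+\sqrt{(1-\alpha_1)(1-\alpha_2)}\le1-\tfrac12(\sqrt{\alpha_1}-\sqrt{\alpha_2})^2.
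\]
It follows that $\mu(\bfw,\bfv)/\mu(\bfu,\bfv)=\sqrt{\alpha_2/\alpha_1}=1+O(\sqrt\delta)$. The function $\tau(\cdot,\bfv)$ is continuous and monotone along the path. Any point in \eqref{eq:straight} is thus reached from $\bfe(\bfv)$ in $O(\Lambda)$ such steps. Since $\Lambda\sqrt\delta=\varepsilon^2$, the claim follows from \eqref{eq:exit}.

\smallskip
\emph{Step 4: the densities.}
Let $\bfv$ and $\bfv'=\bfv+(d,0)$ lie in $\overline B$, where $d\in\{\rho/2,\rho\}$. The number $\mu d/\varepsilon$ lies in $[LA^{-13},LA^{-7}]$, while $\tau(\bfe(\bfv),\bfv)\ge LA^{-5}/2$. So there is a point $\bfu\in\overline\Sigma$ on the backward path from $\bfv$ with $\tau(\bfu,\bfv)=\mu d/\varepsilon$. By \eqref{eq:straight}, $x_\bfv-x_\bfu=(d/\varepsilon)(1+O(\varepsilon^2))$, and hence
\[
 \tau(\bfu,\bfv')-\tau(\bfu,\bfv)=\tfrac12\mu d\,(1+O(\varepsilon)).
\]
Now \eqref{eq:G1} and \eqref{eq:G2} give
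\[
 V(x_\bfv,x_\bfv+d;y_\bfv)=\Phi(\bfu,\bfv')-\Phi(\bfu,\bfv)\ge\tfrac12F\mu d\,(1-C\varepsilon).
\]
If $\bfu$ is instead taken on the backward path from $\bfv'$ with $\tau(\bfu,\bfv')=\mu d/\varepsilon$, then $\bfu\le\bfv$ and the same computation gives the matching upper bound.

For $\bfv'=\bfv+(0,d)$, use $d/(\mu\varepsilon)$ in place of $\mu d/\varepsilon$. By \eqref{eq:cocycle} and \eqref{eq:good}, the difference $\Phi(\bfu,\bfv')-\Phi(\bfu,\bfv)$ equals $H(x_\bfv;y_\bfv,y_\bfv+d)$ up to $O(\delta Fd/(\mu\varepsilon))$. We obtain $H(x_\bfv;y_\bfv,y_\bfv+d)=\frac12F\mu^{-1}d\,(1+O(\varepsilon))$. After integration,
\begin{equation}\label{eq:densities}
 a(B')=\frac{F\mu}2(1+O(\varepsilon)),\qquad b(B')=\frac F{2\mu}(1+O(\varepsilon))
\end{equation}
when $B'$ is $B$ or one of its children. Lemma \ref{lm:good} gives $F=F(\rho)(1+O(\delta))$, so $B$ is regular.
\end{proof}

\section{A central limit theorem across scales}\label{S:CLT}

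We keep the notation of Section \ref{S:State} and the assumption \eqref{eq:B}. Let $\cG_j$ be the $\sigma$-algebra generated by $B_j$ and the whole configuration, including the words. Given the configuration, $(a_j)$ and $(b_j)$ are martingales in this filtration, because the density of a square is the average of the densities of its children. Define the local boost parameter
\[
 \varphi_j=\log\big(a_j/\sqrt{K_j}\big),
\]
with $\varphi_j=0$ if $a_j=0$. The next result is a discrete form of L\'evy's characterization of Brownian motion. It does not use any independence between scales.

\begin{prop}\label{pr:clt}
Let $j_0\le j\le j'\le j_1$ depend on $N$, and fix $\xi\in\bbR$. As $N\to\infty$,
\[
 \bbE\Big[\exp\Big\{\frac{\ii\xi(\varphi_{j'}-\varphi_j)}{\sqrt\Lambda}\Big\}\,\Big|\,\cG_j\Big]-\exp\Big\{-\frac{\xi^2(s_{j'}-s_j)}{2\Lambda}\Big\}\to0\quad\text{in }L^1.
\]
\end{prop}
\begin{proof}
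Constants in this proof may depend on $\xi$. Let $T$ be the minimum of $j'$ and the first $m\ge j$ for which $B_m$ is not regular. This is a stopping time. By Proposition \ref{pr:state}, with probability tending to $1$ we have $T=j'$ and $B_j$ is regular. We condition on $\cG_j$ and assume that $B_j$ is regular. Up to and including time $T$, the increments of $\log a_m$ and $s_m$ are $O(\varepsilon)$, and $a_mb_m=K_m(1+O(\varepsilon))$. At $m=T$ this follows from the regularity of the parent square.

Let $h=\Lambda^{-2}$, so that $\varepsilon=h^3$. Put $\sigma_0=j$ and
\[
 \sigma_{n+1}=T\wedge\min\{m>\sigma_n:\ |\log(a_m/a_{\sigma_n})|\ge h\ \text{ or }\ s_m-s_{\sigma_n}\ge h^2\}.
\]
The increments $I_n=\log(a_{\sigma_{n+1}}/a_{\sigma_n})$ and $J_n=s_{\sigma_{n+1}}-s_{\sigma_n}$ satisfy $|I_n|\le2h$ and $0\le J_n\le2h^2$. The corresponding increment of $\varphi$ is $I_n+J_n/2$, and
\[
 b_{\sigma_{n+1}}/b_{\sigma_n}=e^{-I_n-J_n}(1+O(h^3)).
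\]
Write $\bbE_n$ for the conditional expectation given $\cG_{\sigma_n}$, and work on $\{\sigma_n<T\}$. Optional stopping for the two martingales gives $\bbE_ne^{I_n}=1$ and $\bbE_ne^{-I_n-J_n}=1+O(h^3)$. Expanding both to second order, we obtain
\begin{equation}\label{eq:moments}
 \bbE_nI_n^2=\bbE_nJ_n+O(h^3),\qquad\bbE_nI_n=-\tfrac12\bbE_nJ_n+O(h^3).
\end{equation}

Let $\nu$ be the number of $n$ with $\sigma_n<T$. All of these except possibly the last satisfy $I_n^2+J_n\ge h^2$. By \eqref{eq:moments}, $h^2(\bbE[\nu\,|\,\cG_j]-1)\le2s_{j_1}+Ch^3\,\bbE[\nu\,|\,\cG_j]$. Hence
\begin{equation}\label{eq:blocks}
 \bbE[\nu\,|\,\cG_j]\le C\Lambda h^{-2}.
\end{equation}

The process
\[
 M_m=\exp\Big\{\frac{\ii\xi(\varphi_m-\varphi_j)}{\sqrt\Lambda}+\frac{\xi^2(s_m-s_j)}{2\Lambda}\Big\}
\]
is bounded by a constant. A second order expansion and \eqref{eq:moments} show that $\bbE_nM_{\sigma_{n+1}}=M_{\sigma_n}+O(h^3)$ on $\{\sigma_n<T\}$. Summing over $n$ and using \eqref{eq:blocks} gives $|\bbE[M_T\,|\,\cG_j]-1|\le C\Lambda h\to0$. Finally, $\bbE|M_{j'}-M_T|\le C\,\bbP\{T<j'\}\to0$.
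\end{proof}

It remains to pass from the scale $\rho_*$ to individual lines. The clock $s$ has only $O(\Lambda^{1/3})$ left to run below this scale, so crude bounds are enough.

\begin{prop}\label{pr:gaps}
With probability tending to $1$,
\[
 |\log X(\bfU)+\varphi_{j_1}|\le C\Lambda^{1/3}\qquad\text{and}\qquad\log Y(\bfU)\le\varphi_{j_1}+C\Lambda^{1/3}.
\]
\end{prop}
\begin{proof}
Write $a,b,K,\rho$ for the values at generation $j_1$, and $\bfU=(x,y)$. By \eqref{eq:clock}, $\log K=\frac32\Lambda^{1/3}+O(1)$. All statements below hold with probability tending to $1$. Proposition \ref{pr:state} gives $K/2\le ab\le2K$. Markov's inequality on $\cE$ gives $a,b\le A^2$, and therefore also $a,b\ge A^{-2}$.

Set $d_1=1/(aK)$ and $d_2=1/(bK)$. Both lie in $[A^{-3},A^2]$. Given $\cG_{j_1}$, the point $\bfU$ is uniform in $B_{j_1}$. The conditional probability that a vertical line passes within horizontal distance $d_1$ of $\bfU$ is thus at most $2d_1a+2d_1/\rho$, which tends to $0$. The same argument applies to $H$, so
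\begin{equation}\label{eq:empty}
 V(x-d_1,x+d_1;y)=0,\qquad H(x;y-d_2,y+d_2)=0.
\end{equation}
In particular $X(\bfU)\ge1/(aK)$.

Consider the rectangles of area $K$ with a corner at $\bfU$ and with one side of length $2^m\in[A^{-3}/2,A^2]$, $m\in\bbZ$. There are $O(\Lambda)$ of them, and they lie in $R_0$. By Lemmas \ref{lm:order} and \ref{lm:conc}, each satisfies $S(R)>|Q(R)|$ except with probability at most $C\exp\{-c\Lambda^{1/4}\}$. So all of them do.

Choose such a rectangle with top left corner $\bfU$ and height in $(d_2/2,d_2]$. By \eqref{eq:empty} its left side carries no load. Since $\Phi(R)\ge S(R)>0$, a vertical line crosses its top side. Hence $X(\bfU)\le2K/d_2\le4K^3/a$.

Next choose one with bottom right corner $\bfU$ and width in $(d_1/2,d_1]$. No vertical line crosses its bottom side, and $\Phi(R)-Q(R)>0$. By \eqref{eq:Phi} a horizontal line crosses its right side. Hence $Y(\bfU)\le2K/d_1=2K^2a$. The claim follows by taking logarithms.
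\end{proof}

\section{Proof of the local limit theorems}\label{S:PfLocal}

We now assemble the results of the previous two sections. We treat a random point first, and then pass to a fixed point by monotonicity.

\begin{proof}[Proof of Theorem \ref{th:Cascade}]
Let $j(\theta)$ be the generation used in the definition of $a_N(\theta,\cdot)$. For large $N$ it lies in $[j_0,j_1]$, and \eqref{eq:clock} gives
\begin{equation}\label{eq:theta}
 \log K_{j(\theta)}=\tfrac32(1-\theta)\Lambda+O(1),\qquad s_{j(\theta)}=\tfrac32\theta\Lambda+O(1).
\end{equation}

(a) By \eqref{eq:max} and the assumption on the boundary data, $a_0/F(N)$ and $b_0/F(N)$ are tight. By Markov's inequality given the configuration, so are $a_{j_0}/\sqrt{K_{j_0}}$ and $b_{j_0}/\sqrt{K_{j_0}}$. The product of the last two tends to $1$ in probability by Proposition \ref{pr:state}. Hence $\varphi_{j_0}$ is tight. With $j(1)=j_1$, \eqref{eq:theta} and Proposition \ref{pr:gaps} now show that
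\[
 Z_N(\theta)-\frac{\varphi_{j(\theta)}-\varphi_{j_0}}{\sqrt{3\Lambda/2}}\xrightarrow{p}0\qquad\text{for }0<\theta\le1.
\]
Apply Proposition \ref{pr:clt} to the increments between finitely many values of $\theta$, starting with the last one. This gives the convergence of the joint characteristic functions. The convergence also holds conditionally on $\cG_{j_0}$, in probability.

\smallskip
(b) Let $\widetilde\bbP$ be the law obtained by using $\widetilde\bfU$ in place of $\bfU$. On $\cG_j$ it has density $a_j/a_0$ with respect to $\bbP$, apart from the event $\{a_0=0\}$, whose probability vanishes.

We first compare the two laws on $\cG_{j_0}$. For $j=j_0$, the square $\Sigma$ in the proof of Proposition \ref{pr:state} is $R_0$. Suppose that it is good and that $\cE$ occurs. Then \eqref{eq:zero} gives $V(0,N;y)=F(N)(\sqrt{Ny}+O(\delta N))$, so $a_0=(\frac23+O(\delta))F(N)$. Since $\Phi(\bfo,\bfe(\bfU))=0$, relations \eqref{eq:cocycle}, \eqref{eq:G1} and \eqref{eq:G2} give $\tau(\bfe(\bfU),\bfU)\ge(1-C\delta)\tau(\bfo,\bfU)$ whenever $\bfU=(x,y)$ is at distance at least $N/A$ from the axes. Hence $\mu=\sqrt{y/x}\,(1+O(\delta))$, and \eqref{eq:densities} shows that
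\[
 a_{j_0}/a_0-\tfrac34\sqrt{y/x}\xrightarrow{p}0\qquad\text{under }\bbP.
\]
The variable $\frac34\sqrt{y/x}$ has mean $1$ and its law does not depend on $N$. The densities $a_{j_0}/a_0$ are therefore uniformly integrable. Consequently, events in $\cG_{j_0}$ with vanishing $\bbP$-probability have vanishing $\widetilde\bbP$-probability. In particular, under $\widetilde\bbP$ the variable $\varphi_{j_0}$ is tight, and $B_{j_0}$ is regular with probability tending to $1$.

Now condition on $\cG_{j_0}$, and use the stopping times from the proof of Proposition \ref{pr:clt} with $j=j_0$ and $j'=j_1$. The $n$-th step has density $e^{I_n}$ under $\widetilde\bbP$. Thus \eqref{eq:moments} becomes
\[
 \widetilde\bbE_nI_n^2=\widetilde\bbE_nJ_n+O(h^3),\qquad\widetilde\bbE_nI_n=\tfrac12\widetilde\bbE_nJ_n+O(h^3),
\]
and \eqref{eq:blocks} holds under $\widetilde\bbP$ as well. The partial sums of $I_n-J_n/2$ are then a martingale of total variance $O(\Lambda)$, plus terms whose absolute values have total mean $O(\Lambda h)$. By Doob's inequality, the event
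\[
 \mathcal D=\Big\{\max_{j_0\le m\le T}\big|\log(a_m/a_{j_0})-\tfrac12s_m\big|\le\Lambda^{2/3}\Big\}
\]
has $\widetilde\bbP$-probability tending to $1$. On $\mathcal D$ we have $a_T/a_{j_0}\le\log N$, so
\[
 \widetilde\bbP(\mathcal D\cap\{T<j_1\}\,|\,\cG_{j_0})\le\log N\cdot\bbP(T<j_1\,|\,\cG_{j_0}).
\]
By Proposition \ref{pr:state}, the right-hand side tends to $0$ in $\bbP$-probability, and hence in $\widetilde\bbP$-probability. With $\widetilde\bbP$-probability tending to $1$ we thus have $\log a_{j(\theta)}=\frac12\log K_{j_0}+\frac12s_{j(\theta)}+O(\Lambda^{2/3})$. The claim follows from \eqref{eq:clock} and \eqref{eq:theta}.
\end{proof}

The next lemma uses the same order on configurations as the increasing couplings of \cite{Dril_Lin_24,BBBEJ_25}. We use it to squeeze the model between two others, as in the last step of \cite{BBBEJ_25}.

\begin{lem}\label{lm:monotone}
In a ray model with zero boundary, for any $d_1,d_2>0$, the probability $\bbP\{X(x,y)>d_1,\ Y(x,y)\le d_2\}$ is non-decreasing in $x$ and non-increasing in $y$.
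\end{lem}
\begin{proof}
Let $x\le x'$ and $y\ge y'$. Take one Poisson process of nucleations in the plane. Attach an independent outcome to each ordered pair of nucleations, to be used if the vertical ray of the first meets the horizontal ray of the second. Run the zero-boundary model in the two quadrants with corners $(-x,-y)$ and $(-x',-y')$, and observe both from the origin.

In the intersection of the quadrants, the first process has no sinks and the second has no sources. At a potential meeting point, the vertical ray leaves if and only if it arrives and either the horizontal ray does not arrive or the outcome lets it pass. The symmetric rule holds for the horizontal ray. By induction over these points, in increasing order of the sum of the coordinates, the first process contains all vertical lines of the second, and the second contains all horizontal lines of the first.
\end{proof}

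\begin{proof}[Proof of Theorem \ref{th:LogNormal}]
A boost maps $\bfv$ to $(\sqrt{xy},\sqrt{xy})$, and it multiplies $X$ by $\sqrt{y/x}$ and $Y$ by $\sqrt{x/y}$. We may therefore take $\bfv$ to be the centre of $(0,N]^2$, where $N=2\sqrt{xy}$. Note that $\Lambda=\log\log(xy)+O(1)$.

Condition $\bfU$ to lie in one of the four quarters of $(0,N]^2$. This is an event in $\cG_{j_0}$ of probability $\frac14$. By the proof of Theorem \ref{th:Cascade}(a), the variable $-\log X(\bfU)/\sqrt{3\Lambda/2}$ still converges to a standard Gaussian. The reflection of a critical model in the diagonal is critical, so the same holds for $\log Y(\bfU)/\sqrt{3\Lambda/2}$. By Proposition \ref{pr:gaps}, in any joint subsequential limit the second variable is at most the first. They have the same law, so they are equal. This proves the stated convergence for a uniform point of any quarter.

By Lemma \ref{lm:monotone}, $\bbP\{X(\bfv)>d_1,\,Y(\bfv)\le d_2\}$ lies between the corresponding probabilities for a uniform point of the top left quarter and of the bottom right quarter. Take $d_i=\exp\{z_i\sqrt{3\Lambda/2}\}$. Both bounds tend to $\bbP\{Z>z_1,\,-Z\le z_2\}$, which completes the proof.
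\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Segregation}]
Let $\mathcal I$ be a bounded interval of positive length on the positive horizontal half-axis, with right end at distance $l$ from the origin. Theorem \ref{th:LogNormal}, applied at the left end of $\bfv+\mathcal I$, shows that the probability that no line crosses $\bfv+\mathcal I$ tends to $\frac12$. This event contains $\{X(\bfv)>l+1\}$, and so does $\{X(\bfv)>1\}$. All three events have probability tending to $\frac12$, so they agree up to vanishing probability.

Apply this to each of $m$ equal pieces of $\mathcal I$. Up to vanishing probability, no line crosses $\bfv+\mathcal I$ when $X(\bfv)>1$, and at least $m$ lines do when $X(\bfv)\le1$. The same holds for vertical intervals and $Y(\bfv)$. By Theorem \ref{th:LogNormal}, the events $\{Y(\bfv)>1\}$ and $\{X(\bfv)\le1\}$ also agree up to vanishing probability.
\end{proof}

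\section{Proof of the characterization of $t$-PNG}\label{S:PfStat}

The $t$-PNG model has stationary boundary data: independent Poisson sources and sinks with rates $\lambda$ and $\frac1{\lambda(1-t)}$ are stationary for every $\lambda>0$ \cite[Theorem 1.8]{Dril_Lin_24}. For the converse, fix an arbitrary ray model with stationary boundary data. The main task is to verify \eqref{eq:B} without a moment assumption.

The picture in any quadrant $\bfv+\bbR^2_{>0}$ is again the ray model with these boundary data. By Kolmogorov's extension theorem, it is the restriction of a translation invariant random configuration of nucleations and lines in the plane. In this configuration finitely many lines meet any bounded set.

\begin{lem}\label{lm:balanced}
Almost surely every ray emitted by a nucleation is stopped, and every meeting involves two such rays. The model is balanced.
\end{lem}
\begin{proof}
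Suppose that a translation invariant rule marks at most one point on each horizontal line, and marks only lines that are unbounded to the right. If the strip $\bbR\times[m,m+1]$ contains a marked point, then by stationarity it a.s.\ contains infinitely many with negative abscissa. Infinitely many lines would then cross $\{0\}\times[m,m+1]$. So there are a.s.\ no marked points. The same holds for the other three directions.

Marking the nucleations of the rays that are never stopped shows that there are no such rays. Since $\kappa_H>0$, a horizontal line has only finitely many meetings to the right of any point. If a horizontal line is unbounded to the left and has a meeting, mark its last meeting. We conclude that such lines have no meetings. The same argument applies to vertical lines that are unbounded below.

A horizontal ray emitted by a nucleation thus uses its whole word, and has $1/\kappa_H$ meetings on average. Send a unit of mass from each meeting to the nucleation of its horizontal ray. By the mass transport principle, the intensity of meetings is $\beta_H/\kappa_H$. By symmetry it is also $\beta_V/\kappa_V$.
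\end{proof}

\begin{lem}\label{lm:growth}
If the model is critical, then its stationary boundary data satisfy \eqref{eq:B}.
\end{lem}
\begin{proof}
We first show that the sinks have positive density. A.s.\ there is an $x_0\in(0,1)$ with no source in $(x_0,1]$. Among the nucleations in the strip $(x_0,1]\times\bbR_{>0}$, infinitely many lie to the right of all lower ones. One of these emits a horizontal ray, and this ray meets nothing before abscissa $1$. So the stationary point process of horizontal lines that cross $\{1\}\times\bbR$ is a.s.\ non-empty. By the ergodic theorem its density exists in $(0,\infty]$ a.s., and the same is then true of the sinks.

Put $N'=N(\log N)^2$ and apply \eqref{eq:min} in $R_0=(0,N]\times(0,N']$. Here $\tau(R_0)=N\log N$, so Lemmas \ref{lm:order} and \ref{lm:conc} give
\[
 \bbE[2\,\Osc(R_0)+W(R_0)]\le CN(\log N)^{7/4}.
\]
By Lemma \ref{lm:balanced}, a sink whose ray has a meeting continues a ray from a nucleation in the plane, and its word is a final part of the word of that nucleation. By mass transport, the intensity of meetings on horizontal rays with $k\ge N$ is $\bbE[k\one\{k\ge N\}]\le Ce^{-cN}$. The intensity of nucleations with $k\ge N$ obeys the same bound. Hence $\omega_*\le N+1$ with probability tending to $1$. It follows that
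\[
 \frac1{N'}\min\{V(0,N;N'),\,H(N;0,N')\}\xrightarrow{p}0.
\]

By stationarity, $H(N;0,N')$ has the law of the total initial load of the sinks up to height $N'$. These loads are i.i.d.\ with mean $\kappa_V/\kappa_H>0$. By the first paragraph, $H(N;0,N')/N'$ is therefore bounded away from $0$ in probability. So $V(0,N;N')/N'\to0$ in probability. Again by stationarity, $V(0,N;N')$ has the law of the number of sources in $(0,N]$. The bound on the sinks follows by applying the same argument to the reflected model.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Stationary}]
Suppose that a ray model other than $t$-PNG has stationary boundary data. It is critical by Lemma \ref{lm:balanced}, and Section \ref{S:CLT} applies by Lemma \ref{lm:growth}. By Proposition \ref{pr:clt}, the conditional law of $(\varphi_{j_1}-\varphi_{j_0})/\sqrt{3\Lambda/2}$ given $\cG_{j_0}$ converges in probability to the standard Gaussian law. The limit has no atoms, so the distribution functions converge uniformly. Since $\varphi_{j_0}$ is $\cG_{j_0}$-measurable, it follows that $\bbP\{|\varphi_{j_1}|\le\Lambda^{2/5}\}\to0$.

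By Proposition \ref{pr:gaps}, with probability tending to $1$ the variable $|\log X(\bfU)|$ is finite and larger than $\frac12\Lambda^{2/5}$. But by stationarity the law of $X(\bfU)$ does not depend on $N$. This is a contradiction.
\end{proof}

\end{document}
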